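\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\tA}{\mathsf{A}}
\newcommand{\tB}{\mathsf{B}}
\newcommand{\tC}{\mathsf{C}}
\newcommand{\tD}{\mathsf{D}}
\newcommand{\tE}{\mathsf{E}}
\newcommand{\tF}{\mathsf{F}}
\newcommand{\tG}{\mathsf{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Kb}{\overline{K}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
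\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Adams operations and groups with the same maximal tori]{Adams operations on torsors and almost simple algebraic groups with the same maximal tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Adams operations on the Galois cohomology of quasi-split semi-simple groups over any field of characteristic zero, and show that they preserve maximal tori. This yields non-isomorphic groups of type $\tE_8$ over $\Q(x)$ that have the same maximal tori over every field extension, and so disproves the conjectured triviality of the genus over such fields. Conversely, two absolutely simple groups differ by an invertible Adams operation if and only if their Lie algebras have the same characteristic polynomials over $F[t]$ for all extensions $F$ of the base field.
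\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of the main results}

We pursue two connected aims. The first is to construct power operations on torsors under semi-simple groups over arbitrary fields of characteristic zero. The second is to apply them to the question of how far an almost simple group is determined by its maximal tori.

Over a number field that question has been answered. If two absolutely almost simple groups have the same isogeny classes of maximal tori, then they are isogenous, unless they have type $\tA_\ell$ $(\ell>1)$, $\tD_{2\ell+1}$ or $\tE_6$, or are ``twins'' of types $\tB_\ell$ and $\tC_\ell$; see \cite{PR} and \cite[Prop.~1.3, Th.~1.4]{GR}. Over other fields $K$, Chernousov, A.~Rapinchuk and I.~Rapinchuk study the \emph{genus} of $G$, the set of isomorphism classes of inner $K$-forms of $G$ with the same isomorphism classes of maximal $K$-tori as $G$. Those forms for which this persists over every extension of $K$ make up Merkurjev's \emph{motivic genus}.

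The three exceptional types above are the ones in which the simply connected group has center of order $>2$. The guiding conjecture of the subject (\cite[Conj.~8.10]{RR}, \cite[Conj.~3.3]{R22}) makes two predictions for an absolutely almost simple simply connected $K$-group $G$:
\begin{enumerate}
\item[(C1)] if $K=k(x)$ for a number field $k$, and the center of $G$ has order $\leqslant 2$, then the genus of $G$ has one element;
\item[(C2)] if $K$ is finitely generated of good characteristic, then the genus is finite.
\end{enumerate}
Statement (C1) is known for groups defined over $k$, for types $\tA_1$ and $\tG_2$, and for groups of type $\tF_4$ split by a quadratic extension; see \cite{CRR19} and \cite[\S1]{CRR24}. For recent work on (C2), see \cite{R26}. Our first theorem shows that (C1) is false. We write $r(G)\in H^3(K,\Q/\Z(2))$ for the Rost invariant of a group $G$ of type $\tE_8$ or $\tF_4$.

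\begin{thm}\label{T:E8}
Let $G_1$ be a group of type $\tE_8$ over a field $K$ of characteristic zero such that the order of $r(G_1)$ is divisible by $5$. Then there is a $K$-group $G_2$ of type $\tE_8$, not isomorphic to $G_1$, such that $G_1$ and $G_2$ have the same isomorphism classes of maximal $F$-tori for every extension $F/K$. Such groups $G_1$ exist over $K=k(x)$ for every number field $k$.
\end{thm}

The group $G_2$ comes from a construction that applies uniformly to all types.

\begin{thm}\label{T:Adams}
Let $G$ be an absolutely almost simple group with Coxeter number $h$ over a field $K$ of characteristic zero. To each $n\in\Z$ one can attach an inner form $G^{(n)}$ of $G$, compatibly with field extensions, so that:
\begin{enumerate}
\item $G^{(1)}\simeq G$, the group $G^{(0)}$ is quasi-split, $(G^{(m)})^{(n)}\simeq G^{(mn)}$, and $G^{(n)}$ depends only on $\pm n$ modulo $2h$.
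\item For every extension $F/K$, each maximal $F$-torus of $G$ is isomorphic to a maximal $F$-torus of $G^{(n)}$. If $n$ is prime to $2h$, then $G^{(n)}$ lies in the motivic genus of $G$.
\item If $G$ has type $\tE_8$ or $\tF_4$, then $r(G^{(n)})=n^2\,r(G)$.
\end{enumerate}
\end{thm}

For $n=0$, assertion (2) is Steinberg's theorem on embedding tori into the quasi-split form \cite{St}. For $G=\SL_{1,A}$ one gets $G^{(n)}=\SL_{1,B}$ with $[B]=n[A]$ in the Brauer group.

The groups $G^{(n)}$ arise from maps $\psi^n\colon H^1(F,G_0)\to H^1(F,G_0)$, defined for every quasi-split semi-simple $G_0$ and natural in $F$. We call them \emph{Adams operations}, after the self-maps of classifying spaces in topology. Over local and global fields, power operations were constructed by Borovoi and Reichstein \cite{BR}. Using an appendix by Gille, they also showed that over general fields no power operation can be functorial for all homomorphisms of reductive groups. Ours agree with theirs when both are defined, and we do not require this functoriality.

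The next theorem is a converse. Weak commensurability, as studied in \cite{PR,GR}, compares eigenvalues of integral points. We do the same with $F[t]$ in the role of the ring of integers.

\begin{defn}
Semi-simple $K$-groups $G_1$ and $G_2$ are \emph{isospectral} if for every extension $F/K$ the set
\[
\{\det(\lambda-\ad X)\ :\ X\in \operatorname{Lie}(G_i)\otimes_K F[t] \text{ is regular semi-simple over } F(t)\}
\]
is the same for $i=1$ and $i=2$.
\end{defn}

\begin{thm}\label{T:conv}
Let $G_1$ and $G_2$ be absolutely simple adjoint groups over a field of characteristic zero, and let $h$ be the Coxeter number of $G_1$. Then $G_1$ and $G_2$ are isospectral if and only if $G_2\simeq G_1^{(n)}$ for some $n$ prime to $2h$. In particular, up to isomorphism there are at most $h/2$ such groups $G_2$.
\end{thm}

The proof uses integrality in an essential way. We do not know whether the groups $G^{(n)}$ exhaust the motivic genus, and we do not decide (C2). We can, however, show that the motivic genus is what remains of the genus after a purely transcendental extension. This was conjectured in \cite[Conj.~1.7]{CRR24}, where inner forms of type $\tA$ and type $\tG_2$ were treated.

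\begin{prop}\label{P:kill}
Let $G$ be an absolutely almost simple group over a finitely generated field $k$ of characteristic $\neq2$, let $m$ be the number of its roots, and let $K=k(x_1,\dots,x_m)$. Then every group in the genus of $G_K$ is the base change of a group in the motivic genus of $G$.
\end{prop}

\subsection*{The special case $\tF_4$}
The self-duality of the root system $\tF_4$ provides a square root of $\psi^2$. It shows that the result on isogeny classes quoted above fails over $k(x)$ in this type too.

\begin{thm}\label{T:F4}
Let $G_1$ be a group of type $\tF_4$ over a field $K$ of characteristic zero. Assume that $r(G_1)\ne0$ and that $G_1$ has a maximal torus split by a Galois extension of degree $3$. Then there is a $K$-group $G_2$ of type $\tF_4$, not isomorphic to $G_1$, such that $G_1$ and $G_2$ have the same \underline{isogeny} classes of maximal $F$-tori for every extension $F/K$. Such groups $G_1$ exist over $K=k(x)$ for every number field $k$.
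\end{thm}

\subsection*{Notation}
Except in \S\ref{S:kill}, all fields have characteristic zero. We let $G_0$ denote a quasi-split semi-simple $K$-group with a pinning defined over $K$. Its maximal torus, root system, Weyl group and rank are $T$, $\Phi$, $W$ and $\ell$, and $\g\supset\ft$ are the Lie algebras of $G_0\supset T$. For a right $G_0$-torsor $E$, we write $G_E$ and $\g_E=E\times^{G_0}\g$ for the twists of $G_0$ and $\g$. The character and cocharacter groups of a torus $S$ are $S^*$ and $S_*$. Torsors under commutative groups are written additively.

\section{Regular elements and Steinberg's theorem}\label{S:reg}

This section collects known results of Kostant \cite{Ko}, Donagi--Gaitsgory \cite{DG} and Ng\^o \cite[\S\S1.2, 2.1--2.4]{Ngo}.

Let $\chi\colon\g\to\fc=\g/\!/G_0$ be the adjoint quotient and $\pi\colon\ft\to\ft/W=\fc$ the projection. An element of $\g$ is \emph{regular} if its centralizer has dimension $\ell$. The regular elements form an open set $\g^\reg$ on which $\chi$ is smooth, and \emph{its complement has codimension $3$}.

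Let $e_+$ and $e_-$ be the nilpotent members of the principal $\mathfrak{sl}_2$-triple given by the pinning, and let $\g^{e_-}$ be the centralizer of $e_-$. Then $\chi$ maps the slice $e_++\g^{e_-}$ isomorphically onto $\fc$; the inverse $\kappa\colon\fc\to\g^\reg$ is the Kostant section. The centralizers $J_a=Z_{G_0}(\kappa(a))$ form a smooth \emph{commutative} group scheme $J$ over $\fc$, and the map
\[
G_0\times\fc\to\g^\reg,\qquad (g,a)\mapsto\Ad(g)\kappa(a),
\]
is smooth and surjective. We write $\iota$ for extension of the structure group from $J_a$ to $G_0$. We call $a$ \emph{regular semi-simple} if $\kappa(a)$ is so; in that case $J_a$ is a maximal torus.

Let $E$ be a $G_0$-torsor over a $K$-scheme $U$. The map $\chi$ is also defined on $\g_E$. If $X$ is a section of $\g_E^\reg$ and $a=\chi(X)\in\fc(U)$, then
\[
P(X)=\{e\in E: X=[e,\kappa(a)]\}
\]
is a $J_a$-torsor over $U$, and $\iota(P(X))=E$. (For regular semi-simple elements over a field, this is the invariant used in \cite{Kt}.) Conversely, let $Q$ be a $J_a$-torsor and $E=\iota(Q)$. The element $[q,\kappa(a)]$ does not depend on the local section $q$ of $Q$, so it defines a section $X$ of $\g_E^\reg$ with $\chi(X)=a$ and $P(X)=Q$.

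The centralizer of $X$ in $G_E$ is an inner twist of the commutative group $J_a$, so it is isomorphic to $J_a$. Every maximal torus over a field of characteristic zero is the centralizer of a rational element of its Lie algebra. We obtain the following form of Steinberg's theorem.

\begin{lem}\label{L:St}
Let $F/K$ be a field extension and $E\in H^1(F,G_0)$.
\begin{enumerate}
\item For $a\in\fc(F)$ and $\xi\in H^1(F,J_a)$, we have $\iota(\xi)=E$ if and only if $\xi=P(X)$ for some $X\in\g_E^\reg(F)$ with $\chi(X)=a$.
\item Up to isomorphism, the maximal $F$-tori of $G_E$ are the $J_a$ for which $a\in\fc(F)$ is regular semi-simple and $E\in\iota(H^1(F,J_a))$. In particular, such $a$ exist.
\end{enumerate}
\end{lem}

Assertion (2) holds equally for the twist by $E$ of a central cover of $G_0$, with $J_a$ replaced by its preimage.

\subsection*{Description of $J$ in terms of $T$}
The following is needed only in \S\S\ref{S:F4}--\ref{S:conv}. Let $\widetilde\g$ be the variety of pairs $(X,B)$, where $B$ is a Borel subgroup and $X\in\operatorname{Lie}B$. Its open part $\widetilde\g^\reg$ over $\g^\reg$ is isomorphic to $\g^\reg\times_\fc\ft$. For $(X,B)\in\widetilde\g^\reg$ the centralizer of $X$ lies in $B$, and the projection $B\to T$ gives a $W$-equivariant homomorphism
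\begin{equation}\label{E:j}
j\colon J\times_\fc\ft\to T\times\ft,
\end{equation}
which is an isomorphism over the regular semi-simple locus. By \cite[Th.~11.6]{DG} or \cite[Prop.~2.4.7]{Ngo}, it identifies $J_a$ with the group of $W$-equivariant morphisms $u\colon\pi^{-1}(a)\to T$ such that $\alpha(u(z))=1$ whenever a geometric point $z$ is fixed by a reflection $s_\alpha$. Equivariance already gives $\alpha^\vee(\alpha(u(z)))=1$. So the last condition is automatic if all coroots $\Gm\to T$ are injective.

\section{Adams operations}\label{S:Adams}

We would like to define $\psi^n(\iota(\xi))=\iota(n\xi)$. The difficulty is that a torsor can be written as $\iota(\xi)$ for many unrelated tori. We connect these tori by moving along affine lines in $\g_E^\reg$. Such lines cannot avoid the discriminant hypersurface, but $J$ remains smooth and commutative there.

We use the theorem of Raghunathan and Ramanathan \cite{RaRa}: \emph{in characteristic zero, every torsor on $\A^1_F$ under a connected reductive $F$-group is constant}, i.e., comes from $F$.

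\begin{lem}\label{L:const}
Let $V$ be a finite-dimensional $F$-vector space, $N\subset V$ a closed subvariety of codimension $\geqslant2$, and $\cE$ a $G_0$-torsor on $V\smallsetminus N$. Then the fibers of $\cE$ at any two $F$-points $v,v'$ are isomorphic.
\end{lem}

\begin{proof}
The lines that join $v$ or $v'$ to a point of $N$ sweep out a set of dimension at most $\dim N+1<\dim V$. Choose $v''\in V(F)\smallsetminus\{v,v'\}$ outside this set. The lines $vv''$ and $v'v''$ miss $N$, and $\cE$ is constant on each of them.
\end{proof}

\begin{prop}\label{P:psi}
For every $n\in\Z$ and every extension $F/K$, there is a unique map $\psi^n\colon H^1(F,G_0)\to H^1(F,G_0)$ such that
\begin{equation}\label{E:psi}
\psi^n(\iota(\xi))=\iota(n\xi)\quad\text{for all $a\in\fc(F)$ and $\xi\in H^1(F,J_a)$.}
\end{equation}
These maps commute with field extensions and with pinned automorphisms of $G_0$. Moreover, $\psi^1$ is the identity, $\psi^0$ is trivial, and $\psi^m\psi^n=\psi^{mn}$.
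\end{prop}

\begin{proof}
Fix $E\in H^1(F,G_0)$. Applying the construction of \S\ref{S:reg} to the tautological section over $U=\g_E^\reg$, we get a $\chi^*J$-torsor $P$ on $U$ whose fiber at $X$ is $P(X)$. By Lemma \ref{L:const}, the $G_0$-torsor $\iota(nP)$ has the same fiber at all $F$-points of $U$. Call this fiber $\psi^n(E)$. Then \eqref{E:psi} follows from Lemma \ref{L:St}(1).

Every $E$ has the form $\iota(\xi)$, so uniqueness and the other assertions follow from \eqref{E:psi}. For pinned automorphisms, note that they preserve the Kostant slice.
\end{proof}

\begin{lem}\label{L:2h}
If $G_0$ is absolutely almost simple with Coxeter number $h$, then $\psi^n$ depends only on $n$ modulo $2h$.
\end{lem}

\begin{proof}
Let $S$ be a maximal $F$-torus. The endomorphism $\mu\mapsto\sum_{\alpha}\langle\alpha,\mu\rangle\alpha^\vee$ of $S_*$ commutes with the Weyl group and has trace $2|\Phi|=2h\ell$. So it is multiplication by $2h$. The corresponding endomorphism of $S$ factors through the quasi-trivial torus whose character group is the permutation module on the roots. By Hilbert's Theorem 90, $2h$ kills $H^1(F,S)$. Now apply Lemma \ref{L:St}(2) and \eqref{E:psi}.
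\end{proof}

\begin{lem}\label{L:theta}
There is a $K$-automorphism $\theta$ of $G_0$ that acts by inversion on $J_a$ for every regular semi-simple $a$. Consequently, $\psi^{-1}=\theta_*$.
\end{lem}

\begin{proof}
Let $w_0$ be the longest element of $W$ and $\rho^\vee$ the half-sum of the positive coroots. Let $\theta$ be the pinned automorphism attached to $-w_0$, composed with conjugation by the element $\rho^\vee(-1)$ of the adjoint group.

The linear map $-\theta$ of $\g$ fixes $e_+$ and $e_-$ and preserves $\g^{e_-}$, so it preserves the Kostant slice. It acts on $\ft$ as $w_0$, so it preserves $\chi$. Hence it fixes every $\kappa(a)$. If $a$ is regular semi-simple, $-\theta$ therefore preserves $\operatorname{Lie}J_a$. Since it preserves $\chi$, it acts there through an element of the Weyl group. That element fixes a regular vector, so it is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Adams}\,(1),(2)]
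Write $G$ as the twist of a quasi-split group by a torsor $E$ under its adjoint group $G_0$, and let $G^{(n)}$ be the twist by $\psi^n(E)$. The class $E$ is unique up to pinned $K$-automorphisms, so $G^{(n)}$ is well defined. Assertion (1) follows from Proposition \ref{P:psi} and Lemmas \ref{L:2h} and \ref{L:theta}.

If $E_F$ lies in $\iota(H^1(F,J_a))$, then so does $\psi^n(E_F)$. By Lemma \ref{L:St}(2), every maximal $F$-torus of $G$ occurs in $G^{(n)}$. If $mn\equiv1\pmod{2h}$, the same argument applies to $G^{(n)}$ and $(G^{(n)})^{(m)}\simeq G$.
\end{proof}

\begin{rmk}
The operation of \cite{BR} is functorial for the inclusions of the tori $J_a$ in $G_0$. By \eqref{E:psi} and Lemma \ref{L:St}(2), it coincides with $\psi^n$ over local and global fields of characteristic zero.
\end{rmk}

\section{The Rost invariant and proof of Theorem \ref{T:E8}}\label{S:Rost}

For an absolutely almost simple simply connected group $G$, let $r\colon H^1(F,G)\to H^3(F,\Q/\Z(2))$ be the Rost invariant. An invariant is \emph{normalized} if it vanishes on the trivial torsor. We use the following properties.
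\begin{enumerate}
\item[(R1)] Every normalized invariant of $G$ with values in $H^3(-,\Q/\Z(2))$ is a multiple of $r$ \cite[Part II, Th.~9.11]{GMS}.
\item[(R2)] A homomorphism of such groups multiplies $r$ by its Dynkin index \cite[Part II, \S\S7, 9]{GMS}. In particular, automorphisms preserve $r$.
\item[(R3)] The twisting bijection $\tau\colon H^1(F,G_E)\to H^1(F,G)$ satisfies $r(\tau(\eta))=r(E)+r(\eta)$ \cite[Lemme 7]{Gi}.
\item[(R4)] For $G=\SL_{1,A}$, the torsor given by $b\in F^\times$ has invariant $\pm(b)\cup[A]$, with a sign depending only on conventions \cite{GQ}.
\end{enumerate}

\begin{prop}\label{P:Rost}
If $G_0$ is absolutely almost simple and simply connected, then $r(\psi^n(E))=n^2\,r(E)$ for all $E\in H^1(F,G_0)$.
\end{prop}

\begin{proof}
Write $E=\iota(\xi)$, where $S=J_a$ is a torus, and consider the normalized invariant $I=r\circ\iota$ of $S$. Blinstein and Merkurjev \cite[\S4]{BM} give an exact sequence, natural in the torus $S$,
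\[
H^1(F,S^\circ)\to\operatorname{Inv}^3(S,\Q/\Z(2))_{\mathrm{norm}}\to H^0(F,\operatorname{Sym}^2S^*)/\mathrm{Dec}.
\]
Here $S^\circ$ is the dual torus and $\mathrm{Dec}$ is the subgroup of decomposable elements. The first map is given by cup product, so its image consists of additive invariants.

Apply this to $S\times S\times S$ and the third difference
\[
I(\xi_1+\xi_2+\xi_3)-\sum_{i<j}I(\xi_i+\xi_j)+\sum_iI(\xi_i).
\]
The third difference of a quadratic form is zero, so this invariant is additive. It vanishes on each of the three factors, hence it vanishes identically. Therefore
\[
I(n\xi)=n\,I(\xi)+\binom n2\beta
\]
for some $\beta$ and all $n\in\Z$. By Lemma \ref{L:theta} and (R2), $I(-\xi)=I(\xi)$. This gives $\beta=2I(\xi)$, as required.
\end{proof}

A split group $G_0$ of type $\tE_8$ or $\tF_4$ is its own automorphism group. So $H^1(F,G_0)$ classifies its forms, and $r(G_E)$ is by definition $r(E)$. Proposition \ref{P:Rost} thus completes the proof of Theorem \ref{T:Adams}.

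\subsection*{Torsors coming from a subgroup of type $\tA_{p-1}\times\tA_{p-1}$}
Let $G_0$ be split of type $\tE_8$ or $\tF_4$, and put $p=5$ or $p=3$ respectively. The use of the following subgroup to compute Rost invariants is classical; see \cite{Ch} and \cite{GQ} for $\tE_8$.

The root system has a closed subsystem $\Phi_1\perp\Phi_2$ of type $\tA_{p-1}\times\tA_{p-1}$. The corresponding subgroups are commuting copies of $\SL_p$ that intersect in their common center. Let $m$ be the Dynkin index of the first one. For $\tE_8$ we have $m=1$. For $\tF_4$ one of the $\Phi_i$ is long and the other short; we allow either numbering, and $m$ is $1$ or $2$ according as $\Phi_1$ is long or short.

Let $k$ be a number field and $L/k$ a cyclic extension of degree $p$. Let $w\in W$ be the product of Coxeter elements of $\Phi_1$ and $\Phi_2$. Twist $\ft$ by an isomorphism $\operatorname{Gal}(L/k)\simeq\langle w\rangle$, and let $a\in\fc(k)$ be the image of a regular $k$-point of the twisted space. Then $S=J_a$ is the corresponding twist of $T$. The $\Phi_i$, viewed as sets of roots of $S$, define $k$-subgroups $H_i\subset G_0$. These are inner forms of $\SL_p$ with a common center $Z\subset S$.

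The automorphism $\theta$ inverts $S$. So it preserves $H_i$ and inverts $Z$, and the Tits class of $H_i$ equals its own negative. As $p$ is odd, $H_i$ is split. We identify $Z$ with $\mu_p$ through an isomorphism $H_1\simeq\SL_p$.

Put $S_i=S\cap H_i$ and $\overline S_i=S_i/Z\simeq\mathrm{R}_{L/k}(\Gm)/\Gm$, so that $S/Z=\overline S_1\times\overline S_2$. Let $\partial_i\colon H^1(k,\overline S_i)\to H^2(k,Z)$ be the connecting maps; each has image $\Br(L/k)$. Define
\[
d\colon H^1(k,S)\to H^1(k,\overline S_1)\xrightarrow{\ \partial_1\ }H^2(k,\mu_p).
\]

\begin{lem}\label{L:example}
The homomorphism $d$ is nonzero. For $\xi\in H^1(k,S)$, any extension $F/k$ and $\zeta\in H^1(F,Z)$, we have
\[
r(\iota(\xi+\zeta))=r(\iota(\xi))\pm m\,\zeta\cup d(\xi),
\]
with a sign depending only on conventions.
\end{lem}

\begin{proof}
A pair $(\xi_1,\xi_2)\in H^1(k,\overline S_1\times\overline S_2)$ lifts to $H^1(k,S)$ exactly when $\partial_1\xi_1+\partial_2\xi_2=0$. So the image of $d$ is $\Br(L/k)$. This group is nonzero because at least two primes of $k$ are inert in $L$.

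Twisting by $\xi$ does not change $S$, and it replaces $H_1$ by $\SL_{1,A}$ with $[A]=d(\xi)$. The twisting bijection carries the image of $\zeta$ to $\iota(\xi+\zeta)$. The formula now follows from (R2), (R3) and (R4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:E8}]
Put $G_2=G_1^{(7)}$. Since $2h=60$, Theorem \ref{T:Adams} shows that $G_1$ and $G_2$ have the same maximal tori over every extension. It also gives $r(G_2)-r(G_1)=48\,r(G_1)\neq0$, so $G_2\not\simeq G_1$.

For the last assertion, apply Lemma \ref{L:example} with $F=k(x)$, $\zeta=(x)$ and $d(\xi)\ne0$. The residue of $r(\iota(\xi+\zeta))$ at $x=0$ is $\pm d(\xi)\in\Br(k)$, which has order $5$.
\end{proof}

\begin{rmk}
The counterexample to (C1) does not depend on Proposition \ref{P:Rost}. By \eqref{E:psi} and Lemma \ref{L:example}, the residue of $r(\psi^7\iota(\xi+\zeta))=r(\iota(7\xi+7\zeta))$ is $49$ times that of $r(\iota(\xi+\zeta))$.
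\end{rmk}

\section{Proof of Theorem \ref{T:F4}}\label{S:F4}

Let $G_0$ be split of type $\tF_4$ over $\Q$. There is an isogeny $\varphi\colon T\to T$ with $\varphi^2=2$ that takes short coroots to long coroots, and long coroots to twice short coroots. It normalizes $W$, so its differential $d\varphi$ induces an automorphism $\nu$ of $\fc$. All coroots are injective. By the description of $J$ in \S\ref{S:reg}, the rule $u\mapsto\varphi\circ u\circ(d\varphi)^{-1}$ therefore defines a homomorphism $J\to\nu^*J$, which we also call $\varphi$. It is an isogeny over the regular semi-simple locus. This homomorphism is familiar from Ng\^o's proof of the non-standard fundamental lemma \cite{Ngo}.

The proof of Proposition \ref{P:psi}, with $\varphi(P)$ in place of $nP$, gives a map $\Psi\colon H^1(F,G_0)\to H^1(F,G_0)$, natural in $F$, such that
\[
\Psi(\iota(\xi))=\iota(\varphi\xi)\quad\text{for all $a\in\fc(F)$ and $\xi\in H^1(F,J_a)$.}
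\]
By Lemma \ref{L:St}(2), every maximal torus of $G_E$ is isogenous to a maximal torus of $G_{\Psi(E)}$.

\begin{lem}\label{L:Psi}
We have $\Psi^2=\psi^2$, and $r\circ\Psi=c\cdot r$ for an integer $c\equiv-1\pmod3$.
\end{lem}

\begin{proof}
The composite $J_a\to J_{\nu^2(a)}$ is squaring, followed by the isomorphism obtained by conjugating $2\kappa(a)$ to $\kappa(\nu^2(a))$. Since $2\kappa(a)$ lies in $2e_++\g^{e_-}$, this conjugation is effected by $\rho^\vee(1/2)\in G_0(\Q)$. Hence $\Psi^2=\psi^2$.

The integer $c$ exists by (R1). To compute it, use Lemma \ref{L:example} with $\Phi_1$ long, $F=k(x)$, $\zeta=(x)$ and $d(\xi)\ne0$. The torus $S'=J_{\nu(a)}$ is of the same kind as $S$. Denote the objects attached to it by primes, numbered so that $\varphi(S_i)=S_i'$. Then $\Phi_1'$ is short, and $\varphi\colon S_1\to S_1'$ is an isomorphism matching the coroots of $H_1$ with those of $H_1'$. It identifies $Z$ with $Z'$, compatibly with suitable isomorphisms $H_1\simeq\SL_3\simeq H_1'$. It also identifies $\overline S_1=S/S_2$ with $\overline S_1'=S'/S_2'$. Thus $d'(\varphi\xi)=d(\xi)$, while $m=1$ and $m'=2$.

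By Lemma \ref{L:example}, the residue of $r(\iota(\varphi\xi+\varphi\zeta))$ at $x=0$ is twice that of $r(\iota(\xi+\zeta))$. The latter has order $3$, so $c\equiv2\pmod3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:F4}]
Write $G_1=G_E$ and put $G_2=G_{\Psi(E)}$. The given torus shows that $E=\iota(\xi)$ with $3\xi=0$, and that $3\,r(E)=0$. Hence $r(G_2)=-r(G_1)\neq r(G_1)$, and $\Psi^4(E)=\psi^4(E)=E$.

Over any extension, each maximal torus of $G_1$ is isogenous to one of $G_2$. Applying $\Psi$ three more times gives the reverse statement. Examples over $k(x)$ are provided by the torsors $\iota(\xi+\zeta)$ in the proof of Lemma \ref{L:Psi}.
\end{proof}

\section{Isospectral groups and proof of Theorem \ref{T:conv}}\label{S:conv}

In this section $G_0$ is absolutely simple and adjoint, and $G_1=G_E$. The polynomial $\det(\lambda-\ad X)$ depends only on $\chi(X)$. Let $\delta(X)$ be its coefficient of $\lambda^\ell$, so that $X$ is regular semi-simple if and only if $\delta(X)\ne0$.

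\begin{proof}[Proof of Theorem \ref{T:conv}, ``if'']
Let $X\in\g_E\otimes F[t]$ with $\delta(X)\neq0$. By symmetry, it suffices to find $X'\in\g_{\psi^n(E)}\otimes F[t]$ with $\chi(X')=\chi(X)$.

The non-regular locus has codimension $3$. A dimension count then gives $Y\in\g_E(F)$ such that $X(t)+sY$ is regular at every point $(s,t)$ with $s\ne0$. So $X+sY$ is regular on the complement $U$ of a finite subset of $\A^2_F$. On $U$ we have the torsor $\cE=\iota(nP(X+sY))$, and a section $X'$ of $\g_\cE$ with $\chi(X')=\chi(X+sY)$.

Torsors under a reductive group on a regular surface extend across finitely many closed points \cite[Th.~6.13]{CTS}. So $\cE$ extends to $\A^2_F$, and $X'$ extends by normality. The restriction of $\cE$ to the line $s=0$ is constant by \cite{RaRa}. Evaluating at an $F$-point where $X$ is regular, we see that it is the constant torsor $\psi^n(E)$. The restriction of $X'$ to this line is the required element.
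\end{proof}

For the converse we will construct a single element $X$ for which, generically, every $J_{\chi(X)}$-torsor is a multiple of $P(X)$. We first dispose of one type.

Call a regular semi-simple element $X$ \emph{free} if the values $\alpha(X)$ of the simple roots are linearly independent over $\Q$. Suppose that $X\in\operatorname{Lie}(G_1)\otimes F$ is free, and that $X'\in\operatorname{Lie}(G_2)\otimes F$ is regular semi-simple with the same characteristic polynomial. Then $G_2$ has rank $\ell$, and the eigenvalues span a $\Q$-space of dimension $\ell$, so $X'$ is free too. Consequently,
\begin{equation}\label{E:roots}
\begin{gathered}
\text{the relation $\alpha(X)=\alpha'(X')$ is a Galois-equivariant}\\
\text{isomorphism between the root systems of $G_1$ and $G_2$.}
\end{gathered}
\end{equation}

\begin{lem}\label{L:B}
If $G_1$ has type $\tB_\ell$ $(\ell\geqslant1)$ and $G_2$ is isospectral to $G_1$, then $G_2\simeq G_1$.
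\end{lem}

\begin{proof}
Given $F/K$, choose a maximal $F$-torus $S$ of $G_1$ with $\rk_FS=\rk_FG_1$. Let $X$ be the generic point of $\operatorname{Lie}S$, with residue field $F'$. Then $X$ is free. Isospectrality, followed by the substitution $t=0$, gives an element $X'$ over $F'$ with the same characteristic polynomial. By \eqref{E:roots}, $G_2$ has type $\tB_\ell$ and $\rk_{F'}G_2\geqslant\rk_FG_1$. As $F'/F$ is purely transcendental, $\rk_FG_2\geqslant\rk_FG_1$, and equality follows by symmetry.

So $G_i=\SO(q_i)$, where the $q_i$ have dimension $2\ell+1$ and equal Witt indices over every extension. Such forms are similar by a theorem of Izhboldin \cite{Iz}.
\end{proof}

From now on we assume that $G_0$ is not of type $\tB_\ell$ $(\ell\geqslant 1)$; this also excludes $\tA_1$ and $\tC_2$. Then for every root $\alpha$ there is a root $\beta$ with $\langle\beta,\alpha^\vee\rangle=\pm1$. Hence all coroots $\Gm\to T$ are injective, and $T^W=1$. Also, $T^*\not\subset b\Lambda$ for every integer $b>1$, where $\Lambda$ is the weight lattice.

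\subsection*{Construction of a test element}
A regular semi-simple element $X$ over an extension of $\Kb$ determines the $W$-torsor $\pi^{-1}(\chi(X))$. By the \emph{Galois group} of $X$ we mean the image of the absolute Galois group in $W$.

\begin{lem}\label{L:test}
There exist $X_0\in\g_E\otimes K[t]$ and $0\ne f\in K[t]$ such that, for \emph{every} $Y\in\g_E(\Kb)$, the element $X_0+fY$ is regular semi-simple over $\Kb(t)$ with Galois group $W$.
\end{lem}

\begin{proof}
Identify $\g_E$ with $\g$ over $\Kb$. Let $w\in W$ have order $b$, and let $\omega$ be a primitive $b$-th root of unity. Write a regular vector of $\ft(\Kb)$ as $\sum_{i=0}^{b-1}v_i$ with $wv_i=\omega^iv_i$. Then
\[
X_w=\kappa\Bigl(\pi\Bigl(\sum\nolimits_i s^{i/b}v_i\Bigr)\Bigr)\in\g\otimes\Kb[s]
\]
is regular semi-simple over $\Kb((s))$, with Galois group $\langle w\rangle$. By Krasner's lemma there is an $e$ such that, for each $w$, every element of $\g\otimes\Kb[[s]]$ congruent to $X_w$ modulo $s^e$ has the same properties, up to conjugacy in $W$.

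Choose a finite extension $K'/K$ with $X_w\in\g_E\otimes K'[s]$ for all $w$. Choose primitive elements $t_w$ of $K'/K$ with distinct minimal polynomials $f_w$, and put $f=\prod_wf_w^e$. The substitutions $t\mapsto t_w+s$ give an isomorphism $K[t]/(f)\simeq\prod_wK'[s]/(s^e)$. Let $X_0$ be an element that maps to $(X_w)_w$.

The Galois group of $X_0+fY$ contains an inertia group at each $t_w$, so it meets every conjugacy class of $W$. A finite group is not the union of the conjugates of a proper subgroup, so the Galois group is $W$.
\end{proof}

Let $F=K(\g_E)$, let $Y\in\g_E(F)$ be the generic point, and put
\[
X=X_0+fY,\qquad a=\chi(X),\qquad R=F[t,1/f],\qquad \A'=\Spec K[t,1/f].
\]
The map $(Y,t)\mapsto(X,t)$ is an automorphism of $\g_E\times\A'$. So $\Spec R$ is a localization of $\g_E\times\A'$ on which $X$ is the first projection. In particular, $X$ is free over $F(t)$.

The polynomial $\delta$ is square-free on $\fc$. Indeed, it restricts to $\pm\prod_{\alpha>0}\alpha^2$ on $\ft$, and $\pi$ has ramification index $2$ along the root hyperplanes. Since $\chi$ is smooth on $\g^\reg$, it is square-free on $\g$ as well. Therefore $\delta(X)$ is square-free in $R$.

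Now suppose an element of a form of $\g$ over $R$ is non-regular modulo a prime $\mathfrak p$. Adjoint orbits have even dimension, so its adjoint operator has corank $\geqslant\ell+2$ modulo $\mathfrak p$. All minors of size $\dim\g-\ell$ then lie in $\mathfrak p^2$, and hence so does $\delta$. We conclude that
\begin{equation}\label{E:regular}
\text{every $X'$ over $R$ with $\delta(X')=\delta(X)$ is regular at all points of $\Spec R$.}
\end{equation}
In particular, $P(X)$ is a $J_a$-torsor over $R$.

Put $L=F\otimes_K\Kb$ and $R_L=L[t,1/f]$. Consider the cameral curve $C=\Spec R_L\times_\fc\ft$, with its action of $W$. The element $X$ defines a morphism $C\to\widetilde\g^\reg$, and hence a morphism from $C$ to the flag variety, whose Picard group is $\Lambda$.

\begin{lem}\label{L:Pic}
The map $\Lambda\to\Pic C$ is an isomorphism, and $\mathcal O(C)^\times=R_L^\times$.
\end{lem}

\begin{proof}
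We work over $\Kb$. The variety $\widetilde\g$ is a vector bundle over the flag variety. The complement of $\widetilde\g^\reg$ has codimension $\geqslant2$, because each root hyperplane of a Borel subalgebra contains a regular nilpotent element. So the smooth variety $M=\widetilde\g^\reg\times\A'$ has $\Pic M=\Lambda$ and $\mathcal O(M)^\times=\Kb[t,1/f]^\times$. It is finite and flat over an open subset of $\g\times\A'$, and $C$ is the generic fiber of the flat morphism $Y\colon M\to\g$.

Let $D\subset\g$ be a prime divisor. In the coordinates $(Y,t)$, the scheme $Y^{-1}(D)$ is finite and flat over an open subset of $D\times\A'$. By Lemma \ref{L:test} it is generically a $W$-torsor. This torsor is connected, since otherwise it would be disconnected over $\{Y_0\}\times\A'$ for general $Y_0\in D(\Kb)$, contrary to that lemma. So $Y^{-1}(D)$ is a prime divisor of multiplicity one.

Thus every prime divisor of $M$ that misses $C$ is the divisor of a polynomial in $Y$. Both assertions follow from the localization sequence for $C\subset M$.
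\end{proof}

\begin{prop}\label{P:cyclic}
For every $J_a$-torsor $Q$ over $R$, there is an $n\in\Z$ such that $Q\simeq nP(X)$ over $F(t)$.
\end{prop}

\begin{proof}
Through \eqref{E:j}, $Q$ induces a $W$-equivariant $T$-torsor $\widetilde Q$ on $C$. Over $L(t)$, the points of $Q$ correspond bijectively to the $W$-invariant rational sections of $\widetilde Q$. The class of $\widetilde Q$ is a $W$-equivariant homomorphism
\[
\operatorname{cl}(Q)\colon T^*\to\Pic C=\Lambda.
\]

We claim that $\operatorname{cl}(P(X))$ is the inclusion $T^*\subset\Lambda$. Let $\mathcal L$ be the pullback to $\widetilde\g^\reg$ of the tautological $T$-torsor on the flag variety; its class is this inclusion. It is $G_0$-equivariant, and stabilizers act on its fibers through $j$. Choose a section $\sigma_0$ of $\mathcal L$ over the copy of the affine space $\ft$ that lies above the Kostant slice. Then $(g,z)\mapsto g\sigma_0(z)$ is a $j$-equivariant map from the $J$-torsor $G_0\times\ft\to\widetilde\g^\reg$ to $\mathcal L$. This proves the claim.

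It follows that $W$ acts on $\Pic C=\Lambda$ in the standard way. This action is absolutely irreducible, so $\operatorname{cl}(Q)=n\operatorname{cl}(P(X))$ with $n\in\Q$. Since $T^*\not\subset b\Lambda$ for $b>1$, the number $n$ is an integer. Replacing $Q$ by $Q-nP(X)$, we may assume that $\widetilde Q$ has a section $\sigma$ over $C$. We must show that $Q(F(t))\ne\emptyset$.

Write $w\cdot\sigma=c_w\sigma$. By Lemma \ref{L:Pic}, $(c_w)$ is a cocycle with values in $T(C)=T(R_L)$. Let $\alpha$ be a simple root and $s=s_\alpha$. Then $c_s$ is a morphism from the connected scheme $\Spec R_L$ to $\ker(1+s)\subset T$, a group with identity component $\alpha^\vee(\Gm)$.

The function $\alpha$ on $C$ is not $W$-invariant, so it is not a unit by Lemma \ref{L:Pic}. Let $z$ be a geometric point of $C$ at which it vanishes. Then $s$ fixes $z$, and it fixes any point $\tilde q$ of the fiber $\widetilde Q_z$ that comes from a point of $Q$. If $\sigma(z)=\tau\tilde q$, then
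\[
c_s(z)=s(\tau)\tau^{-1}=\alpha^\vee(\alpha(\tau))^{-1}.
\]
So $c_s$ takes its values in $\alpha^\vee(\Gm)$. As $\alpha^\vee$ is injective, $c_s=\alpha^\vee(u_\alpha)$ for some $u_\alpha\in R_L^\times$.

Because $G_0$ is adjoint, there is $u\in T(R_L)$ with $\alpha(u)=u_\alpha$ for all simple $\alpha$. The section $u\sigma$ is fixed by all simple reflections, hence by $W$. It is the only invariant section over $C$, since $T(R_L)^W=1$. In other words, exactly one point of $Q(L(t))$ gives a section of $\widetilde Q$ that is regular on all of $C$. Since $\ft$, $T$ and $j$ are defined over $K$, this point is fixed by $\operatorname{Gal}(\Kb/K)$. So it lies in $Q(F(t))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:conv}, ``only if'']
By Lemma \ref{L:B} we may keep our assumption on the type. Let $X'\in\operatorname{Lie}(G_2)\otimes F[t]$ be regular semi-simple over $F(t)$ with the same characteristic polynomial as $X$. By \eqref{E:roots}, there is an isomorphism $G_1\to G_2$ over $\overline{F(t)}$ that takes $X$ to $X'$ and differs from its Galois conjugates by inner automorphisms. Its class modulo inner automorphisms is an $F(t)$-point of a finite $K$-scheme, hence a $K$-point. So we can write $G_2=G_{E'}$, with $E'\in H^1(K,G_0)$, in such a way that $\chi(X')=a$.

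By \eqref{E:regular}, $P(X')$ is a $J_a$-torsor over $R$. By Proposition \ref{P:cyclic}, it becomes isomorphic to $nP(X)$ over $F(t)$ for some $n$. Thus $E'$ and $\psi^n(E)$ agree over $F(t)$. This field is purely transcendental over $K$, so specialization gives $G_2\simeq G_1^{(n)}$.

It remains to make $n$ prime to $2h$. By symmetry, $G_1\simeq G_2^{(m)}\simeq G_1^{(mn)}$ for some $m$. Let $e$ be a positive power of $mn$ that is idempotent modulo $2h$; then $G_1^{(e)}\simeq G_1$. The integer $n'=ne+1-e$ is prime to $2h$, and $en'\equiv en\pmod{2h}$. Hence
\[
G_1^{(n')}\simeq G_1^{(en')}\simeq G_1^{(en)}\simeq G_1^{(n)}\simeq G_2.
\]
The bound $h/2$ follows from Theorem \ref{T:Adams}(1).
\end{proof}

\section{Proof of Proposition \ref{P:kill}}\label{S:kill}

In this section the characteristic may be positive. The following lemma is close in spirit to the good reduction arguments of \cite{CRR24}, but it imposes no condition on the residue field.

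\begin{lem}\label{L:spec}
Let $H$ be a semi-simple group and $S$ a torus over a field $F$. If $S$ is isomorphic over $F((t))$ to a maximal torus of $H_{F((t))}$, then $S$ is isomorphic to a maximal $F$-torus of $H$.
\end{lem}

\begin{proof}
Let $F'/F$ be a finite Galois extension that splits $S$, with group $\Gamma$ of order $b$. The Chevalley models of $H_{F'((t))}$ over $F'[[t]]$ with maximal torus $S$ correspond to the hyperspecial points of the apartment of $S$. They form a $\Gamma$-equivariant principal homogeneous set under the coweight lattice, whose class in $H^1$ is killed by $b$.

The substitution $t=s^b$ multiplies this class by $b$. So there is a $\Gamma$-stable model over $F'[[s]]$. It descends to a reductive $F[[s]]$-model of $H_{F((s))}$ that has $S\times_FF[[s]]$ as a maximal torus. A reductive model over a discrete valuation ring is unique up to isomorphism, by work of Nisnevich and Guo; see \cite[\S6]{Guo} or \cite[\S2.2]{CRR24}. Our model is therefore isomorphic to $H\times_FF[[s]]$, and we conclude by reducing modulo $s$.
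\end{proof}

\begin{proof}[Proof of Proposition \ref{P:kill}]
By \cite[Th.~1.3]{CRR24}, adjoining one variable to a finitely generated field of characteristic $\ne2$ produces no members of the genus other than base changes of old ones. Applying this $m$ times, we see that a group in the genus of $G_K$ has the form $H_K$ with $H$ in the genus of $G$.

The variety $\mathcal T$ of maximal tori of $G$ is smooth and $k$-rational of dimension $m$ \cite[XIV, 6.1]{SGA3}, so we may identify $K$ with $k(\mathcal T)$. The generic torus of $G$ is then isomorphic to a maximal torus of $H_K$.

Let $F/k$ be any extension and $S\in\mathcal T(F)$. The completed local ring of $\mathcal T_F$ at $S$ is $F[[t_1,\dots,t_m]]$, and the tautological torus over this ring is isomorphic to the constant torus $S$. We thus get an embedding of $K$ into $F((t_1))\cdots((t_m))$, and over the latter field $S$ is isomorphic to a maximal torus of $H$. Applying Lemma \ref{L:spec} $m$ times, we find that $S$ is isomorphic to a maximal $F$-torus of $H$. The same argument applies with $G$ and $H$ interchanged.
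\end{proof}

\end{document}
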